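\documentclass[a4paper,11pt]{amsart}
\usepackage[textwidth=15cm,textheight=24cm,hmarginratio=1:1,vmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Best constants in the Hardy--Littlewood and Pitt inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hardy and Littlewood proved in 1927 that the Taylor coefficients of $f\in H^p$ satisfy $\sum (n+1)^{p-2}|a_n|^p\le C\|f\|_{H^p}^p$ for $0<p\le2$, and a reverse inequality for $p\ge2$. We show that the best constant is $\pi/\Gamma(1/p)^p$ for every $p\ge1/2$, and for every $p>0$ after a shift of the index. We also find the best constants in the corresponding inequalities for Fourier series in $L^p$, $1<p<\infty$, and in Pitt's inequality with equal exponents, for all admissible power weights on the line and for a range of weights in higher dimensions.
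\end{abstract}

\maketitle

\section{Introduction}

The Hilbert matrix has norm $\pi$ on $\ell^2$. A classical consequence is Hardy's inequality $\sum |a_n|/(n+1)\le\pi\|f\|_{H^1}$ for $f(z)=\sum a_nz^n$, in which $\pi$ cannot be lowered. Hardy and Littlewood \cite{HL} extended it to
\begin{equation}\label{eq:HL}
\sum_{n=0}^\infty (n+1)^{p-2}|a_n|^p\le C\|f\|_{H^p}^p,\qquad 0<p\le2,
\end{equation}
and obtained a reverse inequality for $p\ge2$; see \cite[Chapter 6]{Du}. They also treated Fourier series in $L^p$, $1<p<\infty$. Pitt \cite{Pi} added power weights on both sides. For equal exponents, the Fourier transform version of his inequality reads
\begin{equation}\label{eq:Pitt}
\big\||\xi|^{-\gamma}\hat f\,\big\|_{L^p(\R^d)}\le C\big\||x|^{\beta}f\big\|_{L^p(\R^d)},
\qquad \beta,\gamma\ge0,\quad \beta+\frac dp=\gamma+\frac d{p'}<d,
\end{equation}
where $1<p<\infty$ and $p'=p/(p-1)$. The best constant in \eqref{eq:Pitt} is known for $p=2$ by the work of Herbst \cite{He}, Beckner \cite{Be} and Yafaev \cite{Y}. In the disc, the sharp results concern a relative of \eqref{eq:HL} with a weighted $\ell^2$ norm on the left. They were found by Burbea \cite{Bu} for special exponents, conjectured in general in \cite{BOSZ}, and proved by Kulikov \cite{Ku} for $p<2$ and by Llinares \cite{Ll} for $p>2$. Recently Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ} extended them to a scale of Dirichlet type classes. The extremal functions in these results are reproducing kernels, which do not give the best constant in \eqref{eq:HL}. To our knowledge, that constant has been determined only for $p=1$ and $p=2$.

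In this article we solve the problem for the Hardy spaces and then pass to $L^p$. Theorem \ref{thm:Hp} shows that the best constant in \eqref{eq:HL} and in its reverse is
$$K_p=\frac{\pi}{\Gamma(1/p)^p}$$
for all $p\ge1/2$. The same holds for $p<1/2$ if $n+1$ is replaced by $n+1/(2p)$. Theorem \ref{thm:T} gives the best constants for Fourier series for all $1<p<\infty$. Theorem \ref{thm:Pitt} shows that the best constant in \eqref{eq:Pitt} is
$$\kappa_d(a)=\pi^{a-d/2}\,\frac{\Gamma(\frac{d-a}2)}{\Gamma(\frac a2)},\qquad a=\beta+\frac dp,$$
provided that $\beta\ge(d-1)/p'$ and $\gamma\ge(d-1)/p$. On the line this is the whole range of \eqref{eq:Pitt}. For $d\ge2$ it is only a part, and we do not settle the rest.

The plan of the proof has a parallel in the work of Lindstr\"om, Miihkinen and Wikman \cite{LMW} on the Hilbert matrix, which builds on \cite{DS,BK}. There the operator is written as an average of weighted composition operators. On the Korenblum spaces of order $\alpha\le2/3$ the single function $(1-z)^{-\alpha}$ realizes the norms of all of them, so nothing is lost in averaging and the answer is a Beta integral. Here we decompose the $H^p$ norm itself. We write $\|f\|_{H^p}^p$ as an average of Dirichlet type integrals of the compositions $f(\sqrt t\,z)$. The weight in these integrals is chosen so that the inequality of \cite{BKSZ} is an equality for $f(z)=(1-z)^{-1/p}$ at every $t$. An estimate for the Beta function then completes the proof.

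\section{Preliminaries}

We write $\D$ for the unit disc, $\T$ for the unit circle and $dA$ for area measure normalized by $A(\D)=1$. Norms on $\T$ refer to normalized arc length. For $f$ analytic in $\D$ and $q>0$, put
$$m_q(y)=\frac1{2\pi}\int_0^{2\pi}|f(\sqrt y\,e^{i\theta})|^q\,d\theta .$$
This function is continuous and nondecreasing in $y$, and $\|f\|_{H^q}^q=\sup_{y<1}m_q(y)$. We use the Beta function $B(s,t)=\Gamma(s)\Gamma(t)/\Gamma(s+t)$ and the binomial series
$$(1-z)^{-\alpha}=\sum_{n=0}^\infty c_\alpha(n)z^n,\qquad c_\alpha(n)=\frac{\Gamma(n+\alpha)}{\Gamma(\alpha)\,n!}.$$
For a polynomial $f$ and $\alpha,q>0$, the Dirichlet type integral of \cite{BKSZ} is
\begin{equation}\label{eq:N}
N_{\alpha,q}(f)=|f(0)|^q+\int_0^1(1-y)^{\alpha-1}\,dm_q(y).
\end{equation}
If $f(z)=\sum a_nz^n$, then $m_2(y)=\sum|a_n|^2y^n$. Since $nB(n,\alpha)=1/c_\alpha(n)$ for $n\ge1$, we get
\begin{equation}\label{eq:N2}
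N_{\alpha,2}(f)=\sum_{n}\frac{|a_n|^2}{c_\alpha(n)}.
\end{equation}

The Fourier transform on $\R^d$ is $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}\,dx$. We set
$$\|f\|_{p,a}=\bigg(\int_{\R^d}\big(|x|^a|f(x)|\big)^p\,\frac{dx}{|x|^d}\bigg)^{1/p},$$
so that \eqref{eq:Pitt} becomes $\|\hat f\|_{p,d-a}\le C\|f\|_{p,a}$. The reflection and duplication formulas give, for $0<a<1$,
\begin{equation}\label{eq:kappa}
\kappa_1(a)=\frac{(2\pi)^a}{2\Gamma(a)\cos(\pi a/2)},\qquad \kappa_1(a)\kappa_1(1-a)=1.
\end{equation}

We quote two theorems. The first is a case of Kulikov's monotonicity theorem, and the second is due to Verbitsky and Ess\'en.

\begin{thm}[{\cite[Theorem 2.1]{Ku}}]\label{thm:Ku}
Let $f\not\equiv0$ be a polynomial, let $\sigma>0$, and put $u(z)=|f(z)|^\sigma(1-|z|^2)$ and
$$\mu(\lambda)=\int_{\{z\in\D:\,u(z)>\lambda\}}\frac{dA(z)}{(1-|z|^2)^2}.$$
Then $\lambda(\mu(\lambda)+1)$ is nonincreasing for $0<\lambda<\max_{\D}u$.
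\end{thm}

\begin{thm}[\cite{V,E}]\label{thm:EV}
If $1<p\le2$, $F\in H^p$ and $F(0)=0$, then
$$\|F\|_{H^p}\le\frac1{\cos(\pi/(2p))}\,\|\Re F\|_{L^p(\T)}.$$
\end{thm}

\section{The best constant in the Hardy--Littlewood inequality on $H^p$}

We begin with the test functions $f_\tau(z)=(1-z)^{-\tau}$, which belong to $H^p$ for $0<\tau<1/p$. They show that no constant better than $K_p$ is possible.

\begin{thm}\label{thm:test}
For all $p>0$ and $\delta>0$,
$$\lim_{\tau\to 1/p-}\ \|f_\tau\|_{H^p}^{-p}\sum_{n=0}^\infty(n+\delta)^{p-2}c_\tau(n)^p=K_p .$$
\end{thm}

\begin{proof}
Put $\varepsilon=1-\tau p$. As $\varepsilon\to0$,
$$\|f_\tau\|_{H^p}^p=\frac1\pi\int_0^\pi\Big(2\sin\frac\theta2\Big)^{\varepsilon-1}d\theta=\frac1{\pi\varepsilon}+O(1).$$
By Stirling's formula, $c_\tau(n)=\Gamma(\tau)^{-1}n^{\tau-1}(1+O(1/n))$ uniformly for $\tau$ near $1/p$. Hence the sum in the statement equals
$$\Gamma(\tau)^{-p}\sum_{n\ge1}n^{-1-\varepsilon}+O(1)=\frac{1}{\Gamma(\tau)^{p}\,\varepsilon}+O(1),$$
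and the claim follows.
\end{proof}

The inequality itself needs three lemmas. The first represents the $H^p$ norm by means of the composition operators
$$T_tf(z)=f(\sqrt t\,z),\qquad 0<t<1.$$

\begin{lem}\label{le:average}
For every $p>0$ and every polynomial $f$,
$$\|f\|_{H^p}^p=\frac1\pi\int_0^1N_{1/2,p}(T_tf)\,\frac{dt}{\sqrt{t(1-t)}}.$$
\end{lem}

\begin{proof}
Let $m_p$ be the integral mean of $f$. The mean of $T_tf$ is $y\mapsto m_p(ty)$, so \eqref{eq:N} gives
$$N_{1/2,p}(T_tf)=m_p(0)+\int_0^t\frac{\sqrt t}{\sqrt{t-y}}\,dm_p(y).$$
For $0\le y<1$ we have
$$\int_y^1\frac{dt}{\sqrt{(t-y)(1-t)}}=B\Big(\frac12,\frac12\Big)=\pi .$$
Since $dm_p$ is a positive measure, Tonelli's theorem shows that the right-hand side in the lemma equals $m_p(0)+\int_0^1dm_p=m_p(1)$.
\end{proof}

The next lemma is the contractive inequality of Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ}, in the case that we need. We include a short derivation from Theorem \ref{thm:Ku}.

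\begin{lem}\label{le:mono}
Let $f$ be a polynomial without zeros on $\T$ and let $\sigma>0$. Then $N_{\alpha,\sigma\alpha}(f)^{1/\alpha}$ is a nonincreasing function of $\alpha\in(0,\infty)$.
\end{lem}

\begin{proof}
Write $N(\alpha)=N_{\alpha,\sigma\alpha}(f)$, and let $u$ and $\mu$ be as in Theorem \ref{thm:Ku}. By homogeneity we may assume that $\max_\D u=1$. Inserting
$$(1-y)^{\alpha-1}=1+(1-\alpha)\int_0^y(1-v)^{\alpha-2}\,dv$$
into \eqref{eq:N}, we obtain
\begin{equation}\label{eq:cont}
N(\alpha)=m_{\sigma\alpha}(1)+(1-\alpha)\int_0^1\big(m_{\sigma\alpha}(1)-m_{\sigma\alpha}(v)\big)(1-v)^{\alpha-2}\,dv .
\end{equation}
Let $\alpha$ range over a compact subset of the half-plane $\Re\alpha>0$. The functions $|f|^{\sigma\alpha}$ are then uniformly bounded on $\overline\D$. They are also uniformly Lipschitz near $\T$, because $f$ has no zeros there. Thus $m_{\sigma\alpha}(1)-m_{\sigma\alpha}(v)=O(1-v)$ uniformly, and \eqref{eq:cont} extends $N$ analytically to $\Re\alpha>0$.

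For real $\alpha>1$, formula \eqref{eq:cont} simplifies to
\begin{align*}
N(\alpha)&=(\alpha-1)\int_0^1m_{\sigma\alpha}(v)(1-v)^{\alpha-2}\,dv\\
&=(\alpha-1)\int_\D\frac{u^\alpha\,dA}{(1-|z|^2)^2}
=\alpha(\alpha-1)\int_0^1\mu(\lambda)\lambda^{\alpha-1}\,d\lambda .
\end{align*}
By Theorem \ref{thm:Ku}, the function $h(\lambda)=\lambda(\mu(\lambda)+1)-1$ is nonincreasing on $(0,1)$. It is nonnegative, since $h(1-)\ge0$. Hence there is a positive measure $\nu$ on $(0,1]$ with $h(\lambda)=\nu((\lambda,1])$ for almost every $\lambda$. Substituting $\mu(\lambda)=h(\lambda)/\lambda+1/\lambda-1$, we find that
\begin{equation}\label{eq:rep}
N(\alpha)=1+\alpha I(\alpha),\qquad I(\alpha)=\int_{(0,1]}v^{\alpha-1}\,d\nu(v),
\end{equation}
for $\alpha>1$.

Landau's argument extends \eqref{eq:rep} to all $\alpha>0$. Indeed, $(N(\alpha)-1)/\alpha$ is analytic in the disc $|\alpha-2|<2$ and agrees with $I$ near $2$. For $0<\alpha\le2$, Taylor's formula and monotone convergence therefore give
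$$\frac{N(\alpha)-1}{\alpha}=\sum_{k=0}^\infty\frac{(2-\alpha)^k}{k!}\int_{(0,1]} v\Big(\log\frac1v\Big)^k d\nu(v)=I(\alpha).$$
Finally, $I$ is nonnegative and nonincreasing. If $0<\alpha_1<\alpha_2$, Bernoulli's inequality yields
$$N(\alpha_2)\le1+\alpha_2I(\alpha_1)\le\big(1+\alpha_1I(\alpha_1)\big)^{\alpha_2/\alpha_1}=N(\alpha_1)^{\alpha_2/\alpha_1}.\qedhere$$
\end{proof}

The third lemma is the estimate for the Beta function. We put
$$w_p(n)=\frac1\pi\,c_{1/p}(n)^{1-p}\,B\Big(n+\frac12,\frac1p\Big),\qquad \delta_p=\max\Big\{\frac12,\frac1{2p}\Big\}.$$

\begin{lem}\label{le:beta}
Let $n\ge0$. Then $K_pw_p(n)\ge(n+\delta_p)^{p-2}$ for $0<p\le2$, and the opposite inequality holds for $p\ge2$.
\end{lem}

\begin{proof}
Write $s=1/p$ and $\delta=\delta_p$, and consider
$$Q(n)=\frac{K_pw_p(n)}{(n+\delta)^{p-2}}
=\bigg(\frac{\Gamma(n+1)}{\Gamma(n+s)}\bigg)^{p-1}\frac{\Gamma(n+\frac12)}{\Gamma(n+\frac12+s)}\,(n+\delta)^{2-p}.$$
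Since $(p-1)(1-s)-s=p-2$, Stirling's formula gives $Q(n)\to1$. It is therefore enough to prove that $Q$ is nonincreasing for $p\le2$ and nondecreasing for $p\ge2$.

Let $A_1$, $A_2$ and $A_3$ be the mean values of $v\mapsto1/(n+v)$ over the following intervals: $[\frac12,\frac12+s]$, the interval with endpoints $s$ and $1$, and $[\delta,\delta+1]$. If $s=1$, then $A_2$ is the value at $1$. We have
\begin{align*}
\log\frac{Q(n)}{Q(n+1)}&=\log\frac{n+\frac12+s}{n+\frac12}-(p-1)\log\frac{n+1}{n+s}-(2-p)\log\frac{n+\delta+1}{n+\delta}\\
&=sA_1-(p-1)(1-s)A_2-(2-p)A_3\\
&=\frac{(p-1)^2}{p}\,(A_1-A_2)+(2-p)(A_1-A_3).
\end{align*}
The mean of a convex function over an interval with a given midpoint increases with the length of the interval. The first two intervals have midpoint $(1+s)/2$ and lengths $s$ and $|1-s|$. Hence $A_1\ge A_2$ for $p\le2$ and $A_1\le A_2$ for $p\ge2$. It remains to check that $A_1\ge A_3$ for all $p$.

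\textbf{(1)} Case $p\le1$. The third interval also has midpoint $(1+s)/2$, and its length is $1\le s$. So $A_1\ge A_3$ by convexity.

\textbf{(2)} Case $p\ge1$. The first interval is an initial part of the third, which is $[\frac12,\frac32]$. So $A_1\ge A_3$ because $1/(n+v)$ decreases.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:Hp}
Let $f(z)=\sum_{n\ge0}a_nz^n$. If $0<p\le2$ and $f\in H^p$, then
\begin{equation}\label{eq:main1}
\sum_{n=0}^\infty(n+\delta_p)^{p-2}|a_n|^p\le\frac{\pi}{\Gamma(1/p)^p}\,\|f\|_{H^p}^p .
\end{equation}
If $2\le p<\infty$ and the sum is finite, then $f\in H^p$ and
\begin{equation}\label{eq:main2}
\sum_{n=0}^\infty(n+\delta_p)^{p-2}|a_n|^p\ge\frac{\pi}{\Gamma(1/p)^p}\,\|f\|_{H^p}^p .
\end{equation}
Both constants are best possible. They remain so if $\delta_p$ is replaced by any larger number, in particular by $1$ when $p\ge1/2$.
\end{thm}

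\begin{proof}
Let $0<p\le2$, let $f\not\equiv0$ be a polynomial, and write $s=1/p$. For all but finitely many $t$, the polynomial $T_tf$ has no zeros on $\T$. We apply Lemma \ref{le:mono} to it with $\sigma=2p$ and compare the values at $\alpha=1/2$ and $\alpha=s\ge1/2$. By \eqref{eq:N2},
\begin{equation}\label{eq:step1}
N_{1/2,p}(T_tf)\ge N_{s,2}(T_tf)^{p/2}=\bigg(\sum_n\frac{|a_n|^2t^n}{c_s(n)}\bigg)^{p/2}.
\end{equation}
The numbers $\rho_n=(1-t)^sc_s(n)t^n$, $n\ge0$, are positive and have sum $1$. Jensen's inequality gives
\begin{equation}\label{eq:step2}
\begin{split}
\bigg(\sum_n\frac{|a_n|^2t^n}{c_s(n)}\bigg)^{p/2}
&=(1-t)^{-1/2}\bigg(\sum_n\rho_n\Big|\frac{a_n}{c_s(n)}\Big|^2\bigg)^{p/2}\\
&\ge(1-t)^{s-1/2}\sum_nc_s(n)^{1-p}|a_n|^pt^n .
\end{split}
\end{equation}
Integrating in $t$ and using Lemma \ref{le:average}, we obtain
\begin{equation}\label{eq:step3}
\|f\|_{H^p}^p\ge\frac1\pi\sum_nc_s(n)^{1-p}|a_n|^p\int_0^1t^{n-1/2}(1-t)^{s-1}\,dt=\sum_nw_p(n)|a_n|^p .
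\end{equation}
Now Lemma \ref{le:beta} gives \eqref{eq:main1} for polynomials. The general case follows from Fatou's lemma, since polynomials are dense in $H^p$ and each coefficient is a continuous functional.

If $p\ge2$, then $s\le1/2$ and $p/2\ge1$. The inequalities \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} are all reversed, and so is the one in Lemma \ref{le:beta}. This proves \eqref{eq:main2} for polynomials. If the sum is finite, it follows that the Taylor polynomials of $f$ form a Cauchy sequence in $H^p$, and \eqref{eq:main2} holds in the limit.

Increasing $\delta_p$ weakens both inequalities, and Theorem \ref{thm:test} shows that the constant is sharp for every shift.
\end{proof}

For $p=1$ we recover Hardy's inequality in the form $\sum|a_n|/(n+\frac12)\le\pi\|f\|_{H^1}$. A shift is unavoidable for small $p$. Indeed, $K_p\to0$ as $p\to0$, whereas $f=1$ forces $C\ge1$ in \eqref{eq:HL}.

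\section{The best constants for Fourier series and Fourier transforms}

As before, we start with the lower bound.

\begin{thm}\label{thm:lower}
Let $1<p<\infty$ and $0<a<d$. If $\|\hat f\|_{p,d-a}\le C\|f\|_{p,a}$ for all Schwartz functions $f$ on $\R^d$, then $C\ge\kappa_d(a)$.
\end{thm}

\begin{proof}
For $L>0$ let
$$g_{a}(x)=\int_{-L}^{L}\exp\big(-\pi e^v|x|^2\big)\,e^{av/2}\,dv .$$
Taking Fourier transforms of the Gaussians and replacing $v$ by $-v$ gives $\hat g_{a}=g_{d-a}$. In the variable $y=\log|x|^2$, the function $|x|^ag_a(x)$ is the convolution $\chi_{[-L,L]}*k_a$, where
$$k_a(y)=\exp(-\pi e^y)e^{ay/2},\qquad \|k_a\|_{L^1(\R)}=\pi^{-a/2}\Gamma(a/2).$$
This convolution has $L^p(\R)$ norm at most $(2L)^{1/p}\|k_a\|_{L^1}$, and it is at least $\int_{-M}^Mk_a$ on $[-L+M,L-M]$. Its norm is therefore asymptotic to $(2L)^{1/p}\|k_a\|_{L^1}$ as $L\to\infty$. Consequently
$$C\ge\lim_{L\to\infty}\frac{\|g_{d-a}\|_{p,d-a}}{\|g_a\|_{p,a}}=\frac{\|k_{d-a}\|_{L^1}}{\|k_a\|_{L^1}}=\kappa_d(a).\qedhere$$
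\end{proof}

The next lemma reduces Fourier series to power series. It is a consequence of an inequality of Kalaj \cite{Ka}. We derive it from Theorem \ref{thm:EV} by the averaging device of Marcinkiewicz and Zygmund.

\begin{lem}\label{le:split}
Let $1<p\le2$, let $g$ and $h$ be polynomials, and put $f(z)=g(z)+\overline{zh(z)}$ on $\T$. Then
$$\|g\|_{H^p}^p+\|h\|_{H^p}^p\le2\Big(2\cos\frac\pi{2p}\Big)^{-p}\|f\|_{L^p(\T)}^p .$$
\end{lem}

\begin{proof}
Denote by $E$ the average over $\varphi\in[0,2\pi]$, and let $b_p=E|\cos\varphi|^p$. For complex numbers $X$ and $Y$, a shift of $\varphi$ and two applications of the concavity of $x^{p/2}$ give
\begin{equation}\label{eq:rot}
\begin{split}
E|e^{i\varphi}X+e^{-i\varphi}Y|^p&=E\big((|X|+|Y|)^2\cos^2\varphi+(|X|-|Y|)^2\sin^2\varphi\big)^{p/2}\\
&\ge b_p\big(2|X|^2+2|Y|^2\big)^{p/2}\ge2^{p-1}b_p\big(|X|^p+|Y|^p\big).
\end{split}
\end{equation}
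Put $F_\varphi(z)=e^{i\varphi}zg(z^2)+e^{-i\varphi}zh(z^2)$. Then $F_\varphi(0)=0$, and $\Re F_\varphi(z)=\Re(e^{i\varphi}zf(z^2))$ on $\T$. By \eqref{eq:rot} and Theorem \ref{thm:EV},
$$2^{p-1}b_p\big(\|g\|_{H^p}^p+\|h\|_{H^p}^p\big)\le E\|F_\varphi\|_{H^p}^p\le\Big(\cos\frac\pi{2p}\Big)^{-p}b_p\|f\|_{L^p(\T)}^p .\qedhere$$
\end{proof}

We also need the usual passage from the circle to the line.

\begin{lem}\label{le:transfer}
Let $1<p\le2$, and suppose that
$$\sum_{n\in\Z}(|n|+1)^{p-2}|\hat g(n)|^p\le C^p\|g\|_{L^p(\T)}^p$$
for all $g\in L^p(\T)$. Then $\|\hat f\|_{p,1/p'}\le C\|f\|_{L^p(\R)}$ for all $f\in L^1(\R)\cap L^p(\R)$.
\end{lem}

\begin{proof}
By truncation and Fatou's lemma we may assume that $f$ has compact support. For large $N$, apply the hypothesis to $g(e^{2\pi ix})=f(Nx)$, $|x|\le1/2$. Since $\hat g(n)=N^{-1}\hat f(n/N)$, this gives
$$\frac1N\sum_{n\in\Z}\Big(\frac{|n|+1}N\Big)^{p-2}\Big|\hat f\Big(\frac nN\Big)\Big|^p\le C^p\|f\|_{L^p(\R)}^p .$$
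The left-hand side is the integral of a step function that tends to $|\xi|^{p-2}|\hat f(\xi)|^p$ for $\xi\ne0$. Fatou's lemma finishes the proof.
\end{proof}

\begin{thm}\label{thm:T}
Let $1<p\le2$ and $f\in L^p(\T)$. Then
\begin{equation}\label{eq:T}
\sum_{n\in\Z}\Big|n+\frac12\Big|^{p-2}|\hat f(n)|^p\le\frac{2\pi}{\big(2\Gamma(1/p)\cos\frac{\pi}{2p}\big)^p}\,\|f\|_{L^p(\T)}^p .
\end{equation}
For $2\le p<\infty$ and $f\in L^p(\T)$ the opposite inequality holds. In both cases the constant is best possible, and it remains so if $|n+\frac12|$ is replaced by $|n|+1$.
\end{thm}

\begin{proof}
By \eqref{eq:kappa}, the constant in \eqref{eq:T} is $\kappa_1(1/p)^p$.

\textbf{(1)} Case $1<p\le2$. By density and Fatou's lemma we may take $f$ to be a trigonometric polynomial. Then $f=g+\overline{zh}$, where
$$g(z)=\sum_{n\ge0}\hat f(n)z^n,\qquad h(z)=\sum_{n\ge0}\overline{\hat f(-n-1)}\,z^n .$$
Here $\delta_p=1/2$, so Theorem \ref{thm:Hp} bounds the sum in \eqref{eq:T} by $K_p(\|g\|_{H^p}^p+\|h\|_{H^p}^p)$. Lemma \ref{le:split} now gives \eqref{eq:T}. Since $|n+\frac12|\le|n|+1$, the version with $|n|+1$ follows. Its constant cannot be lowered, by Lemma \ref{le:transfer} and Theorem \ref{thm:lower} with $d=1$ and $a=1/p$.

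\textbf{(2)} Case $2\le p<\infty$. Let $\omega_n$ be either $|n+\frac12|$ or $|n|+1$. We have $(p-2)/p+(p'-2)/p'=0$. By Parseval's formula and duality, the inequality
$$\|f\|_{L^p(\T)}\le C\Big(\sum\omega_n^{p-2}|\hat f(n)|^p\Big)^{1/p}$$
holds for all $f\in L^p(\T)$ if and only if
$$\Big(\sum\omega_n^{p'-2}|\hat g(n)|^{p'}\Big)^{1/p'}\le C\|g\|_{L^{p'}(\T)}$$
holds for all $g\in L^{p'}(\T)$. By the first case, the least such $C$ is $\kappa_1(1/p')=1/\kappa_1(1/p)$.
\end{proof}

We finish with Pitt's inequality. The condition on $a$ below is equivalent to $\beta\ge(d-1)/p'$, $\gamma\ge(d-1)/p$ and $\beta+d/p<d$ in the notation of \eqref{eq:Pitt}. For $d\ge2$ the proof uses a weighted estimate for the Radon transform of the kind studied by Rubin \cite{R}.

\begin{thm}\label{thm:Pitt}
Let $1<p<\infty$, $d\ge1$ and $d-\min\{1/p,1/p'\}\le a<d$. Then
$$\|\hat f\|_{p,d-a}\le\kappa_d(a)\,\|f\|_{p,a}$$
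for all $f\in L^1(\R^d)$, and the constant is best possible.
\end{thm}

\begin{proof}
In view of Theorem \ref{thm:lower}, only the inequality has to be proved.

\textbf{(1)} Case $d=1$. Here $1/2\le a<1$ and $1-a\le1/p\le a$. For bounded functions $u$ with compact support in $\R\setminus\{0\}$, define
$$Su(\xi)=|\xi|^{1-a}\int_\R|x|^{-a}u(x)e^{-2\pi ix\xi}\,dx .$$
Theorem \ref{thm:T} and Lemma \ref{le:transfer}, with exponent $1/a$, show that $S$ has norm at most $\kappa_1(a)$ on $L^{1/a}(dx/|x|)$. The bilinear form
$$\int_\R Su(\xi)v(\xi)\,\frac{d\xi}{|\xi|}=\int_\R\int_\R|x\xi|^{-a}e^{-2\pi ix\xi}u(x)v(\xi)\,dx\,d\xi$$
is symmetric, so the same bound holds on $L^{1/(1-a)}(dx/|x|)$. By the Riesz--Thorin theorem it holds on $L^p(dx/|x|)$. Taking $u=|x|^af$, we obtain the inequality for bounded $f$ with compact support in $\R\setminus\{0\}$. It extends to $f\in L^1(\R)$ by truncation and Fatou's lemma.

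\textbf{(2)} Case $d\ge2$. Put $b=a-d+1$, so that $\max\{1/p,1/p'\}\le b<1$. For $\theta$ in the unit sphere $\mathbb S^{d-1}$, let $R_\theta f(t)$ be the integral of $f$ over the hyperplane $x\cdot\theta=t$. The one-dimensional Fourier transform of $R_\theta f$ is $r\mapsto\hat f(r\theta)$. Polar coordinates and the first case give
\begin{equation}\label{eq:slice}
\begin{split}
\|\hat f\|_{p,d-a}^p&=\frac12\int_{\mathbb S^{d-1}}\int_\R|\hat f(r\theta)|^p|r|^{(1-b)p-1}\,dr\,d\theta\\
&\le\frac{\kappa_1(b)^p}2\int_{\mathbb S^{d-1}}\int_\R|R_\theta f(t)|^p|t|^{bp-1}\,dt\,d\theta .
\end{split}
\end{equation}
With $c=\pi^{(d-1)/2}\Gamma(b/2)/\Gamma(a/2)$, two standard Beta integrals read
$$R_\theta\big(|x|^{-a}\big)(t)=c|t|^{-b},\qquad \frac12\int_{\mathbb S^{d-1}}|x\cdot\theta|^{b-1}\,d\theta=c|x|^{b-1}.$$
By the first of these and H\"older's inequality on the hyperplane,
$$|R_\theta f(t)|^p|t|^{bp-1}\le c^{p-1}|t|^{b-1}R_\theta\big(|x|^{a(p-1)}|f|^p\big)(t).$$
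We insert this in \eqref{eq:slice} and use the second integral to get
$$\|\hat f\|_{p,d-a}^p\le\kappa_1(b)^pc^p\int_{\R^d}|f(x)|^p|x|^{a(p-1)+b-1}\,dx=\big(c\,\kappa_1(b)\big)^p\|f\|_{p,a}^p .$$
Since $c\,\kappa_1(b)=\kappa_d(a)$, the proof is complete.
\end{proof}

\end{document}
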